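# Long-time stability of large solutions of the perturbed KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic KdV equation under a local Hamiltonian perturbation of size ε. For almost every smooth initial datum, of any size, the KdV actions are stable for times ε^{-r}, for every r. The same holds near almost every N-gap torus. For every datum of finite energy, the actions are stable beyond the time scale 1/ε. We also prove the conjecture of Korotyaev and Kuksin that the nonlinear part of the KdV Hamiltonian is strictly concave on the whole positive cone of ℓ².

## 1. Introduction

Let $H^s$ be the Sobolev space of real mean-zero functions on $\mathbb T=\mathbb R/\mathbb Z$. Consider
$$u_t=-u_{xxx}+6uu_x+\varepsilon\,\partial_x\big(f_u(x,u)\big).\tag{1}$$
Here $f$ is 1-periodic in $x$, real for real arguments, and holomorphic on $\{|\operatorname{Im}x|<\sigma_0\}\times\mathbb C$. The Hamiltonian is $H_0+\varepsilon P$, where
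$$H_0=\int(\tfrac12u_x^2+u^3)\,dx,\qquad P=\int f(x,u)\,dx .$$
For $\varepsilon=0$ the actions $I=(I_n)_{n\ge1}$ are conserved, and $H_0=\sum(2\pi n)^3I_n+H^*(I)$. Huang and Kuksin [HK, §4.6, Problem 4.18] asked for a long-time stability theorem for Hamiltonian perturbations of KdV.

### Previous results

* Kappeler and Montalto [KMon] proved stability of most finite-gap tori for times $O(\varepsilon^{-2})$. To my knowledge this is the longest time known for general perturbations (1) near large tori. They considered longer times unlikely in their generality, because of fourth-order resonances.
* Huang [H2] treated all finite-gap tori for times $O(\varepsilon^{-1})$, assuming a higher Sobolev bound. For (1) he verifies that bound on a short interval $[0,T_*/\varepsilon]$. His longer-time estimates for (1) are conditional.
* For large data far from finite-gap tori, there are averaging theorems for typical data on times $O(\varepsilon^{-1})$, for instance [H1] for smoothing perturbations. Arbitrary polynomial times are known for generic *small* solutions [BeG1].
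* Korotyaev and Kuksin [KK] proved that $H^*$ is concave on the positive cone $\ell^2_+$ and conjectured strict concavity everywhere. Coercivity of the Hessian is known near $0$ [KMMT], on an open dense set [KMol], and at finite-gap points [H2].

### New results

Write $|I|_2$ for the $\ell^2$ norm and $\|I\|_*=\sum n^3|I_n|$ for the energy norm.

**Theorem 1 (strict concavity).** For every $R$ there is $c>0$ such that $d^2H^*(I)(k,k)\le-c|k|_2^2$ for all real $k\in\ell^2$ and all $I\in\ell^2_+$ with $|I|_2\le R$.

**Theorem 2 (all data).** For every $R$ there are $\varepsilon_0,c,C>0$ with the following property. If $0<\varepsilon<\varepsilon_0$ and $\|u(0)\|_{H^1}\le R$, then the solution of (1) exists for $|t|\le c\,\varepsilon^{-1}\sqrt{\log(1/\varepsilon)}$. On that interval $\|u(t)\|_{H^1}\le C$ and
$$|I(t)-I(0)|_2\le\varepsilon^{1/4}+\frac{C\varepsilon|t|}{\sqrt{\log(1/\varepsilon)}} .$$

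Put $\alpha=(2\pi)^{-3}\nabla H^*$, and let $\|\cdot\|_{\mathbb T}$ be the distance to $\mathbb Z$. For a finitely supported integer sequence $k$, put $W(k)=\prod_n(1+n|k_n|)$.

Call $I\in\ell^2_+$ **Diophantine** if $I_n=O(n^{-s})$ for every $s$, and for every $p$ there are $\gamma,\tau>0$ such that
$$\|k\cdot\alpha(I)\|_{\mathbb T}\ge\gamma W(k)^{-\tau}\quad\text{whenever }k\ne0\text{ and }\sum_{n:\,I_n=0}|k_n|\le p.\tag{2}$$
This is a variant of Bourgain's condition [B2].

**Theorem 3 (all polynomial times).** Let $I^0$ be Diophantine, $0<b<1$ and $r>0$. For all sufficiently small $\varepsilon>0$, every $H^1$ solution of (1) with $\|I(0)-I^0\|_*\le\varepsilon^b$ exists for $|t|\le\varepsilon^{-r}$ and satisfies there
$$\|I(t)-I^0\|_*\le2\varepsilon^b .$$

**Theorem 4 (Diophantine tori are typical).**

(a) Let $w_n$ be nonincreasing, with $w_n\ge e^{-C_0n}$ for some $C_0$, and $w_n=O(n^{-s})$ for every $s$. Let $X_n\ge0$ be independent random variables with uniformly bounded densities and means. Then $I=(w_nX_n)$ is almost surely Diophantine.

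(b) For every $N$, Lebesgue-almost every $I\in(0,\infty)^N$, extended by zero, is Diophantine.

Part (a) covers Gaussian measures in Birkhoff coordinates, of any amplitude. Part (b) raises the stability time from $\varepsilon^{-2}$ to $\varepsilon^{-r}$, for analytic $f$ and in the energy norm.

I do not claim exponential times, or polynomial times for every datum. On their shorter intervals, [KMon] and [H2] control higher Sobolev norms and allow any finite set of open gaps. The result of [KMon] also gives tighter confinement and allows smooth $f$.

### Method

The starting point is the proof by Bambusi and Gérard [BG] of a Nekhoroshev theorem for the Benjamin–Ono equation, which follows Lochak [L]. One freezes the frequencies in global Birkhoff coordinates, averages along the frozen linear flow, and confines the actions by concavity and energy.

Three of their inputs are missing here: an explicit Hamiltonian, nearby periodic frequency vectors, and a bounded perturbing vector field. We replace them by a factorization of the Hessian (§3), by almost periods (§5), and by the analyticity of a gauged solution map (§§4, 6).

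## 2. Known facts

Let $h^s$ be the space of sequences $(z_n)_{n\ne0}$ with $\|z\|_s^2=\sum|n|^{2s+1}|z_n|^2<\infty$. Call $z$ real if $z_{-n}=\bar z_n$. Put $I_n=z_nz_{-n}$ and $(\mathcal R_\theta z)_{\pm n}=e^{\pm i\theta_n}z_{\pm n}$.

**(K1)** [KP, KMT; see also HK, §3]. There is a canonical map $\Psi$ which, for each $s\ge-1$, is a bianalytic diffeomorphism from $H^s$ onto real $h^s$. For $s=1$, both $\Psi$ and $\Psi^{-1}$ are bounded on bounded sets. The Hamiltonian flow of $I_n$ is $\mathcal R_{te_n}$, and $M:=\frac12\int u^2=\sum2\pi nI_n$.

**(K2)** [KMMT, KMol]. $H^*$ is holomorphic on a complex $\ell^2$-neighbourhood of $\ell^2_+$. The KdV frequencies are $\omega_n=(2\pi)^3(n^3+\alpha_n)$, and $\alpha_n=O(1/n)$ for $u\in L^2$.

**(K3)** [KMT; KMol, §2]. Let $\Delta$ be the discriminant of $-\partial_x^2+u$. Let $\lambda_0$ be the bottom of the spectrum and $G_0=\{\lambda_0\}$. Let $G_n=[\lambda_n^-,\lambda_n^+]$ be the gaps, $\gamma_n$ their lengths, and $\mu_n\in G_n$ the zeros of $\Delta'$. Uniformly on compact subsets of $H^{-1}$,
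$$\sum\gamma_n^2/n^2\le C,\qquad|\lambda-\lambda'|\asymp|n^2-j^2|\quad(\lambda\in G_n,\ \lambda'\in G_j,\ n\ne j).$$

**(K4)** [KP, KK]. Let $I\in(0,\infty)^N$, so that exactly the first $N$ gaps are open. Put $S=(\lambda-\lambda_0)\prod_{j\le N}(\lambda-\lambda_j^-)(\lambda-\lambda_j^+)$. The quasimomentum $p$ is holomorphic on the plane slit along $(-\infty,\lambda_0]$ and $G_1,\dots,G_N$. It satisfies
$$2\cos p=\Delta,\qquad p'=\frac{\prod_{j\le N}(\lambda-\mu_j)}{2\sqrt S},\qquad p=\lambda^{1/2}-\frac M4\lambda^{-3/2}-\frac{H_0}{16}\lambda^{-5/2}+\cdots .\tag{3}$$
Its boundary values on $G_n$ are $p_\pm=\pi n\pm iv$, where $v\ge0$ vanishes at the endpoints, and $I_n=\frac2\pi\int_{G_n}v$. The band edges and the $\mu_j$ are analytic in $I$.

## 3. The Hessian: proof of Theorem 1

We vary the spectral curve, in the spirit of Krichever and of Bikbaev–Kuksin [BK]. For $I\in(0,\infty)^N$ define the $N\times N$ matrix
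$$A_{nj}=-\frac2\pi\int_{G_n}\frac{v'(\lambda)}{\lambda-\mu_j}\,d\lambda .$$
Integration by parts gives
$$A_{nj}=-\frac2\pi\int_{G_n}\frac{v(\lambda)}{(\lambda-\mu_j)^2}\,d\lambda<0\qquad(n\ne j).\tag{4}$$

**Lemma 5.** The matrix $A$ is invertible, the vector $s=A^{-1}I$ satisfies $s_j\ge I_j/A_{jj}>0$, and
$$(\partial_n\partial_jH^*)_{n,j\le N}=-48\,A^{-T}\operatorname{diag}\big(s_jv''(\mu_j)^2\big)A^{-1}.$$

*Proof.* Let $\partial$ be the derivative in $I$ in a direction $k\in\mathbb R^N$. The function $w=-\partial p/p'=-\partial\Delta/\Delta'$ is meromorphic, with at most simple poles at $\mu_1,\dots,\mu_N$ and no others. By (3),
$$w=\sum_j\frac{c_j}{\lambda-\mu_j},\qquad\sum c_j=\tfrac12\partial M=\pi\sum nk_n,\qquad\sum\mu_jc_j=\tfrac18\,\omega\cdot k .$$
Differentiating $I_n=\frac2\pi\int_{G_n}v$ gives $k=Ac$. Since $k$ is arbitrary, $A$ is invertible and
$$\sum_n\pi nA_{nj}=1,\qquad A^T\omega=8\mu.\tag{5}$$
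Thus $(nA_{nj})$ has negative off-diagonal entries and positive column sums. By the Neumann series its inverse has nonnegative entries. Hence $s\ge0$, and $A_{jj}s_j\ge I_j$.

Define
$$E(\lambda)=24\int_{\lambda_0}^\lambda\Big(\zeta-\sum_j\frac{s_j}{\zeta-\mu_j}\Big)p'(\zeta)\,d\zeta .$$
Since $\int_{G_n}\lambda v'=-\frac\pi2I_n$, the equation $As=I$ says that the periods around the gaps vanish. So $E$ is single-valued on the slit plane. The sum $E_++E_-$ vanishes on $(-\infty,\lambda_0)$ and equals a constant $2\tilde\omega_n$ on $G_n$. Also $E=8\lambda^{3/2}+O(\lambda^{-1/2})$.

Therefore $Ep'=4\lambda+O(1/\lambda)$, and its only jumps are $2i\tilde\omega_nv'$ across the $G_n$. Cauchy's formula gives
$$E(\zeta)p'(\zeta)=4\zeta+\frac1\pi\sum_n\tilde\omega_n\int_{G_n}\frac{v'(\lambda)}{\lambda-\zeta}\,d\lambda.\tag{6}$$
Let $\zeta\to\mu_j$, where $p'$ and $v'$ vanish. We obtain $A^T\tilde\omega=8\mu$, so $\tilde\omega=\omega$.

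Now let $\Phi=\partial E+wE'$, the derivative of $E$ at fixed $p$. It is bounded near the band edges, because there $p$ is a local coordinate on the spectral curve. The function $\Phi p'$ is $O(1/\lambda)$ at infinity, and its only jumps are $2i(\partial\omega_n)v'$. Its value at $\mu_j$ is
$$-24c_js_jp''(\mu_j)^2=24c_js_jv''(\mu_j)^2 .$$
Cauchy's formula shows that this value also equals $-\frac12(A^T\partial\omega)_j$. Since $c=A^{-1}k$, the lemma follows. ∎

The potentials with $|I|_2\le R$ form a precompact subset of $H^{-1}$. By (K3), the following estimates are therefore uniform in $N$ and in $|I|_2\le R$.

On $G_n$, formula (3) reads
$$v'(\lambda)=\chi_n(\lambda)\frac{\mu_n-\lambda}{\sqrt{(\lambda_n^+-\lambda)(\lambda-\lambda_n^-)}},\qquad\chi_n\asymp\frac1n .$$
Indeed $\lambda-\lambda_0\asymp n^2$, and the factor coming from gap $j\neq n$ has logarithm $O(\gamma_j/(j|n-j|))$. These logarithms have a bounded sum by Cauchy–Schwarz. Consequently
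$$A_{nn}\asymp\frac1n,\qquad|v''(\mu_n)|\ge\frac c{n\gamma_n},\qquad I_n=\frac2\pi\int_{G_n}(\mu_n-\lambda)v'\ge\frac{c\gamma_n^2}n .$$
Put $B_{nj}=jA_{nj}$ and $D_j=48j^2s_jv''(\mu_j)^2$. Lemma 5 and (4) give
$$d^2H^*=-B^{-T}\operatorname{diag}(D_j)B^{-1},\quad D_j\ge c,\quad B_{nn}\asymp1,\quad|B_{nj}|\le\frac{CI_n}{(n-j)^2}\ \ (n\ne j).\tag{7}$$
Schur's test gives $\|B\|_{\ell^2\to\ell^2}\le C$. Hence
$$-d^2H^*(k,k)\ge c|B^{-1}k|_2^2\ge c'|k|_2^2 .$$
For general $I$ and finitely supported $k$, apply this to $(I_n+2^{-N}n^{-5})_{n\le N}$ and let $N\to\infty$, using (K2). Density in $k$ proves Theorem 1. ∎

## 4. An analytic solution map

We use the translation gauge of Staffilani and of [CKSTT]. Let $\Pi$ remove the spatial mean. If
$$\begin{aligned}\dot a&=-\varepsilon\int f_{uu}(x+a,v)\,dx,\\ v_t+v_{xxx}&=\Pi\big[(6v+\varepsilon\Pi f_{uu}(x+a,v))v_x+\varepsilon f_{xu}(x+a,v)\big],\end{aligned}\tag{8}$$
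then $u(t,x)=v(t,x-a(t))$ solves (1), and $I(u)=I(v)$.

**Proposition 6.** For every $R$ there are $T,\varepsilon_0>0$ with the following property. For complex $\varepsilon,a_0,v_0$ with $|\varepsilon|<\varepsilon_0$, $|\operatorname{Im}a_0|<\sigma_0/4$ and $\|v_0\|_{H^1}<R$, system (8) has a solution $G^t_\varepsilon(a_0,v_0)=(a(t),v(t))$ on $[-T,T]$. The map
$$(\varepsilon,a_0,v_0)\mapsto(a-a_0,v)\in C([-T,T];\mathbb C\times H^1_{\mathbb C})$$
is bounded and holomorphic. Real data give real solutions, and smooth data give smooth solutions.

*Proof.* Let $\xi$ be the time frequency and $\varsigma=\xi-(2\pi n)^3$. Put $\|w\|_{s,b}=\|\langle n\rangle^s\langle\varsigma\rangle^b\hat w\|_{L^2}$ and
$$\|w\|_Y=\|w\|_{1,1/2}+\|\langle n\rangle\hat w\|_{\ell^2_nL^1_\xi},\qquad\|w\|_Z=\|w\|_{1,-1/2}+\|\langle n\rangle\langle\varsigma\rangle^{-1}\hat w\|_{\ell^2_nL^1_\xi}.$$
Let $\eta(t)$ be a smooth cutoff equal to 1 on $[-1,1]$, and $\eta_T=\eta(\cdot/T)$. We use these standard facts ([B1, §7], [CKSTT, §3]):

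* $Y\subset C_tH^1$, $L^2_tH^1\subset Z$, and $\|w\|_{L^4}\lesssim\|w\|_{0,1/3}$.
* After multiplication by $\eta$, the Airy flow maps $H^1\to Y$, and its Duhamel operator maps $Z\to Y$.
* For mean-zero $w_1,w_2$, we have $\|\Pi(w_1w_2)\|_Z\lesssim\|w_1\|_{0,1/2}\|w_2\|_{0,1/3}+\|w_1\|_{0,1/3}\|w_2\|_{0,1/2}$.

With the usual time-localization bounds, the last estimate gives
$$\|\Pi(\eta_T^2w_1w_2)\|_Z\lesssim T^{1/8}\|w_1\|_{0,1/2}\|w_2\|_{0,1/2}.\tag{9}$$

To handle $f$, define
$$\|w\|_{\mathcal B}=\|\hat w\|_{L^1}+\|w\|_{0,1/2}+\|\mathcal F^{-1}(\langle n\rangle|\hat w|)\|_{L^4}.$$
Each term is monotone in $|\hat w|$, the last by Plancherel. We have $Y\subset\mathcal B$.

The space $\mathcal B$ is a Banach algebra. For the first term use Young's inequality. For the third use $\langle n\rangle\le\langle n_1\rangle+\langle n_2\rangle$ and $L^4\cdot L^\infty\subset L^4$. For the second, the identity $n^3-n_1^3-n_2^3=3nn_1n_2$, with $n=n_1+n_2$, gives
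$$\langle\varsigma\rangle^{1/2}\lesssim\langle\varsigma_1\rangle^{1/2}+\langle\varsigma_2\rangle^{1/2}+\langle n_1\rangle\langle n_2\rangle ,$$
and we use $L^2\cdot L^\infty\subset L^2$ and $L^4\cdot L^4\subset L^2$.

Let $g=\sum g_l(x)u^l$ be $f_{uu}$ or $f_{xu}$. Let $a\in C^1_b$ with $|\dot a|<1$ and $|\operatorname{Im}a|<\sigma_0/2$. By Cauchy's estimates, the norm of $\eta g_l(x+a(t))$ in $H^1_tH^4_x\subset Y$ decays faster than any exponential in $l$. So $(a,v)\mapsto\eta g(x+a,v)\in\mathcal B$ is holomorphic, and bounded when $v$ is bounded in $Y$.

Write (8) in integral form. Use $\eta f_{uu}$ in the first equation, and use the right side
$$\Pi\big[\eta_T^2(6v+\varepsilon\Pi\eta f_{uu})v_x+\varepsilon\eta^2f_{xu}\big]$$
in the second. By (9) and $\eta\mathcal B\subset L^2_tH^1$, for small $T$ and $\varepsilon_0$ this is a uniform holomorphic contraction on a ball of $C^1_b\times\Pi Y$. Its fixed point is holomorphic in the parameters.

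Replacing $(a_0,v_0)$ by $(a_0+h,v_0(\cdot+h))$ translates $v$ by $h$. For smooth $v_0$ the data depend smoothly on $h$, so $v$ is smooth in $x$, and hence in $t$. The same applies to derivatives in $\varepsilon$, in $a_0$, and in smooth directions of $v_0$. ∎

By an $H^1$ solution of (1) we mean the resulting limit of smooth solutions. It conserves $H_0+\varepsilon P$. For small $\varepsilon$, it continues as long as it stays in a fixed ball of $H^1$.

The reflection $(t,x)\mapsto(-t,-x)$ preserves the actions and the class of equations (1). We therefore consider only $t\ge0$.

## 5. Proof of Theorem 2

By approximation we may assume that $u$ is smooth. By the Gagliardo–Nirenberg inequality there is $R_1=R_1(R)$ such that
$$M(u)\le M(u(0))+1,\quad H_0(u)\le H_0(u(0))+1\quad\Longrightarrow\quad\|u\|_{H^1}\le R_1 .$$
We work on an interval where $\|u\|_{H^1}\le2R_1$. Then $z=\Psi(u)$ lies in a closed real ball $\mathcal Z$ of $h^1$.

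This ball is convex, and compact in $h^0$. So $\Psi^{-1}$ and $d\Psi^{-1}$, taken from $h^0$ to $L^2$, are bounded and Lipschitz on it. Regard $P$ as a function of $z$, and put $g(z)=\nabla_\theta P(\mathcal R_\theta z)|_{\theta=0}$. Since $dP(u)$ is integration against $f_u(x,u)$, we have on $\mathcal Z$
$$|dP(z)\zeta|\le C\|\zeta\|_0,\qquad|g(z)|_{\ell^1}\le C,\qquad|g(z)-g(z')|_{\ell^1}\le C\|z-z'\|_0 .$$
Since $\partial_x(f_u(x,u))$ is bounded in $L^2$, the equations of motion are
$$\dot z_{\pm n}=\pm i\omega_n(I)z_{\pm n}+\varepsilon V_{\pm n},\qquad\|V\|_0\le C,\qquad\dot I=-\varepsilon g(z).$$

**An almost period.** Fix $t_0$, and put $I^0=I(t_0)$ and $\omega^0=\omega(I^0)$. Let $K=\lfloor\frac1{16}\log\frac1\varepsilon\rfloor$ and $\kappa=K^{-1/2}$.

Cut the $n$th circle of $\mathbb T^K$ into $\lceil K/n\rceil$ equal arcs. This gives at most $(2K)^K/K!\le\varepsilon^{-1/8}$ boxes. By Dirichlet's box principle, some multiple $T\in[\varepsilon^{-1/4},\varepsilon^{-3/8}]$ of $\varepsilon^{-1/4}$ satisfies $\|T\omega_n^0/2\pi\|_{\mathbb T}\le n/K$ for $n\le K$. For $n>K$ this inequality is trivial. Hence
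$$\|\mathcal R_{T\omega^0}z-z\|_0\le C\kappa^2\qquad(z\in\mathcal Z).\tag{10}$$
Put $\rho=\kappa/T$. Then $\rho\le\varepsilon^{1/4}$ and $\varepsilon=o(\rho^2)$.

**Confinement.** Suppose $t_1>t_0$ is the first time at which $|I-I^0|_2=\rho$. On $[t_0,t_1]$ put $\beta=\omega(I)-\omega^0$. Then $|\beta|_2\le C\rho$ and $|\dot\beta|_2\le C\varepsilon$. By Theorem 1,
$$c\rho^2\le-\Big[H^*(I)-\nabla H^*(I^0)\cdot I\Big]_{t_0}^{t_1}=\varepsilon\int_{t_0}^{t_1}\beta\cdot g(z)\,dt.\tag{11}$$
Let $\bar P$ and $\bar g$ be the averages of $P\circ\mathcal R_{s\omega^0}$ and $g\circ\mathcal R_{s\omega^0}$ over $0\le s\le T$. By (10),
$$\frac d{dt}\bar P(z)=\frac{P(\mathcal R_{T\omega^0}z)-P(z)}T+\beta\cdot\bar g(z)+O(\varepsilon)=\beta\cdot\bar g(z)+O(\kappa\rho).\tag{12}$$
For $t_0\le t\le t_1-T$ and $0\le s\le T$ we have $\|z(t+s)-\mathcal R_{s\omega^0}z(t)\|_0\le C\rho T$. Therefore
$$\beta(t)\cdot\bar g(z(t))=\frac1T\int_0^T\beta(t+s)\cdot g(z(t+s))\,ds+O(\rho^2T+\varepsilon T).$$
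The error is $O(\kappa\rho)$. Integrate in $t$. The end intervals contribute $O(\rho T)=O(1)$, and this bound also covers the case $t_1-t_0<T$. Thus
$$\Big|\int_{t_0}^{t_1}\beta\cdot(g-\bar g)\,dt\Big|\le C+C\kappa\rho(t_1-t_0).$$
With (11) and (12), this gives $c\rho^2\le C\varepsilon+C\varepsilon\kappa\rho(t_1-t_0)$. Hence
$$\rho\le C\varepsilon\kappa(t_1-t_0).$$

**Iteration.** Start at $t_0=0$ and restart at each exit time, with a new $T$ and $\rho$. The exit times do not accumulate, since $\rho\ge\kappa\varepsilon^{3/8}$. Summing the completed steps and the last incomplete one gives
$$|I(t)-I(0)|_2\le\varepsilon^{1/4}+C\varepsilon\kappa t .$$
Finally, $H_0$ changes by $O(\varepsilon)$, and for every $J$
$$|M(t)-M(0)|\le CJ^{3/2}|I(t)-I(0)|_2+CJ^{-2}.$$
Choose $J$ large, and then $c$ and $\varepsilon_0$ small. For $t\le c/(\varepsilon\kappa)$ we get $\|u\|_{H^1}\le R_1$, which closes the bootstrap. ∎

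## 6. Proof of Theorem 3

Write $\alpha^0=\alpha(I^0)$. The first lemma allows finitely many arbitrarily high modes in a small divisor. The induction is that of Bernier and Grébert [BeG2].

**Lemma 7.** For every $p$ there are $c,\tau'>0$ such that, for every $K$,
$$\|(k+\ell)\cdot\alpha^0\|_{\mathbb T}\ge cW(k)^{-\tau'}$$
whenever $k\ne0$ is supported in $[1,K]$ with $\sum_{I^0_n=0}|k_n|\le p$, and $\ell$ is supported in $(K,\infty)$ with $|\ell|_1\le p$.

*Proof.* Use (2) with $2p$. Write $\ell=\sum_{i=1}^q\pm e_{n_i}$, with $q=|\ell|_1$ and $n_1\le\dots\le n_q$. Put $W_i=W(k)\prod_{j\le i}(1+n_j)$.

The sum of $k$ and the first $i$ terms of $\ell$ has divisor at least $\gamma W_i^{-\tau}$. By (K2), the remaining terms change the divisor by at most $Cp/n_{i+1}$. Take the first $i\ge0$ for which $i=q$ or $Cp/n_{i+1}\le\frac12\gamma W_i^{-\tau}$. Then the full divisor is at least $\frac12\gamma W_i^{-\tau}$.

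For $j<i$ we have $W_{j+1}\le CW_j^{\tau+1}$. So $\tau'=\tau(\tau+1)^p$ works. ∎

Fix an integer $m>2+r/b$ and a number $0<\eta<\min(\frac16,\frac1b-1)$. Put
$$\delta=\varepsilon^b,\qquad\rho=\delta^{2/3},\qquad\nu=\delta^\eta .$$
Constants may depend on $I^0,f,b,r$, but not on $\varepsilon$.

### Step 1. Replacing the PDE by a bounded vector field

Use coordinates $w=(a,z)\in\mathbb C\times h^1$, where $z=\Psi(v)$. Let $\mathcal T$ be the compact real torus $\{I=I^0\}$, and let $t_*=1/(4\pi^2)$.

Iterate Proposition 6 finitely many times. For $|t|\le t_*$, the maps $G^t_\varepsilon-\mathrm{id}$ are then bounded and holomorphic for small $\varepsilon$ on a uniform complex neighbourhood of $\mathbb R\times\mathcal T$. Since $t_*(2\pi n)^3\in2\pi\mathbb Z$,
$$G_0^{t_*}(a,z)=(a,\mathcal R_{2\pi\alpha(I)}z).$$

Let $\Omega(\xi,\zeta)=\int(\partial_x^{-1}\xi)\zeta$ be the symplectic form. Its pullback under $(a,v)\mapsto v(\cdot-a)$ is
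$$\tilde\Omega=\Omega-da\wedge dM .$$
This is a closed holomorphic 2-form, invariant under all $\mathcal R_\theta$. If $X_n$ generates the $n$th rotation, then $\tilde\Omega(X_n,\cdot)=dI_n$.

Call a holomorphic vector field $V$ *exact* if $\tilde\Omega(V,\cdot)$ has zero integral over every loop. Exactness is preserved by rotations and by uniform limits. By Cartan's formula it is also preserved by Lie brackets.

For some $\sigma>0$, the field
$$V_\varepsilon=(\partial_\varepsilon G_\varepsilon^{t_*})\circ G_\varepsilon^{-t_*}$$
is bounded and holomorphic on the $\sigma$-neighbourhood of $\mathbb R\times\mathcal T$. We claim that it is exact.

Let $u$ be a smooth real solution of (1), let $\xi=\partial_\varepsilon u$ with $\xi(0)=0$, and let $\zeta$ solve the linearized equation. Then $\frac d{dt}\Omega(\xi,\zeta)=dP(u)\zeta$. Integrating over $[0,t_*]$ and pulling back gives
$$\tilde\Omega(V_\varepsilon,\cdot)=d\int_0^{t_*}\tilde P\circ G_\varepsilon^{-t}\,dt,\qquad\tilde P(a,v)=\int f(x+a,v)\,dx .$$
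This identity extends by density and analytic continuation, which proves the claim.

The field $X=2\pi\sum(\alpha_n(I)-\alpha^0_n)X_n$ is also exact, since $\alpha$ is a gradient. Let $\mathcal R=\mathcal R_{2\pi\alpha^0}$. Choose smooth functions $\chi_1,\chi_2$ on $[0,1]$ that increase from 0 to 1, with derivatives supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. Then $G_\varepsilon^{t_*}$ is $\mathcal R$ followed by the time-one map of
$$\tilde F(s)=\chi_1'(s)X+\varepsilon\chi_2'(s)V_{\varepsilon\chi_2(s)} .$$
Define $F(j+s)=(\mathcal R^{j+1})^*\tilde F(s)$ for $j\in\mathbb Z$ and $0\le s\le1$. The solution of $\dot w=F(s,w)$ with $w(0)=(0,\Psi(u(0)))$ satisfies $w(j)=\mathcal R^{-j}G_\varepsilon^{jt_*}w(0)$. In particular,
$$I(w(j))=I(u(jt_*)).\tag{13}$$

Call a family of fields *admissible* if it is bounded and continuous in $s$, real, exact, and satisfies $F(s+1)=\mathcal R^*F(s)$. Our family $F$ is admissible.

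### Step 2. Averaging

For $0<\lambda\le1$ put
$$\mathcal D_\lambda=\{w:\operatorname{dist}(w,\mathbb R\times\mathcal T)<\lambda\sigma,\ \|I-I^0\|_*<\lambda\rho\},$$
$$|V|_\lambda=\sup_{s}\sup_{\mathcal D_\lambda}\Big(\frac{\|V\|}\sigma+\frac{\|dI\cdot V\|_*}\rho\Big).$$
Since $dI\cdot X=0$, we have $|F|_1\le\mu:=C(\rho+\varepsilon/\rho)\le C'\delta^{1/3}$.

The flow $\phi_U^l$ of a field $U$ maps $\mathcal D_{\lambda-d}$ into $\mathcal D_\lambda$ for complex times $|l|<d/|U|_\lambda$. Apply Cauchy's inequality along this flow to the pair $(V,dI\cdot V)$, and then exchange $U$ and $V$. This gives
$$|[U,V]|_{\lambda-d}\le\tfrac2d|U|_\lambda|V|_\lambda .$$
It follows that $|\mathrm{ad}_U^jV|_{\lambda-d}\le j!\,(2e|U|_\lambda/d)^j|V|_\lambda$. If $|U|_\lambda\le d/(4e)$, the Lie series yields
$$|(\phi_U^l)^*V-V|_{\lambda-d}\le\tfrac{4e}d|U|_\lambda|V|_\lambda\qquad(0\le l\le1).\tag{14}$$

Fix a real Schwartz function $\varphi$ of integral 1 whose Fourier transform is supported in $[-1,1]$. Put
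$$\varphi_\nu(s)=\nu\varphi(\nu s),\qquad\psi_\nu(s)=\mathbf 1_{s>0}-\int_{-\infty}^s\varphi_\nu .$$
Then $\|\psi_\nu\|_{L^1}=C/\nu$.

We iterate as in Neishtadt [N]. Suppose the field is $Z+E$, with both parts admissible. Initially $Z=0$ and $E=F$. Put $U=\psi_\nu*E$, with convolution in $s$, so that $\dot U=E-\varphi_\nu*E$. The substitution $w=\phi^1_{U(s)}(w')$ produces the field
$$(\phi_U^1)^*(Z+E)-\int_0^1(\phi_U^l)^*\dot U\,dl=(Z+\varphi_\nu*E)+E' .$$
Both new parts are admissible. By (14),
$$|E'|_{\lambda-d}\le\frac C{d\nu}\big(|Z|_\lambda+|E|_\lambda\big)|E|_\lambda .$$

Make $6m$ steps with $d=1/(12m)$. Throughout, $|Z|\le C\mu$, and each step gains a factor $C\mu/\nu\le C\delta^{1/6}$. We obtain
$$\dot w'=Z(s,w')+E(s,w'),\qquad|Z|_{1/2}\le C\mu,\qquad|E|_{1/2}\le C\delta^m,\tag{15}$$
where the Fourier transform of $Z$ in $s$ is supported in $[-\nu,\nu]$.

The change $w\mapsto w'$ is real and maps $\mathcal D_{1/4}$ into $\mathcal D_{1/2}$. It satisfies
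$$\|I(w')-I(w)\|_*\le C\rho\mu/\nu\le C(\rho^2+\varepsilon)/\nu=o(\delta).\tag{16}$$

### Step 3. The averaged field almost preserves the low actions

Take $\tau'$ from Lemma 7 with $p=10m$. Fix $L\ge4$ with $5m\tau'/L<\eta$, and put $K=\lfloor\delta^{-1/(4L)}\rfloor$. Since $I^0$ decays rapidly,
$$\sum_{n>K}n^3I_n^0=o(\delta).\tag{17}$$

**Claim.** If $w=(a,z)$ is real, $\|I-I^0\|_*\le4\delta$ and $n\le K$, then $|dI_n\cdot Z(s,w)|\le C\delta^m$.

Split $z=z^{\le}+z^>$ at the index $K$. For $j\le K$ define
$$y_j=\begin{cases}y_0,&I_j^0>0,\ j\le j_0,\\ L\log j,&I_j^0>0,\ j>j_0,\\ L\log K,&I_j^0=0.\end{cases}$$
Here $j_0$ is large and $y_0>0$ is small, both independent of $\varepsilon$, so that $2\sum j^3I_j^0(e^{y_j}-1)^2\le(\sigma/4)^2$. Consider
$$\Gamma(s,\theta,\zeta)=(dI_n\cdot Z)(s,a,\mathcal R_\theta z^\le+\zeta),$$
where $|\operatorname{Im}\theta_j|\le y_j$, and $\zeta$ is supported on the high modes with $\|\zeta\|_1\le\delta^{2/5}$.

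These points lie in $\mathcal D_{1/2}$. Indeed, $z$ is within $\sqrt{8\delta}$ of $\mathcal T$ and $e^{y_j}\le\delta^{-1/4}$, so their distance to $\mathbb R\times\mathcal T$ is at most $\sigma/4+o(1)$. Complex rotations preserve the actions, so $\|I-I^0\|_*=O(\delta^{4/5})=o(\rho)$. Thus $\Gamma$ is holomorphic and bounded by 1.

Expand $\Gamma=\sum_{k\in\mathbb Z^K}\sum_{l\ge0}e^{ik\cdot\theta}\Gamma_{k,l}(s,\zeta)$, with $\Gamma_{k,l}$ homogeneous of degree $l$ in $\zeta$. Write $|k|_y=\sum y_j|k_j|$. Since $\|z^>\|_1\le C\delta^{1/2}$, Cauchy's estimates give
$$|\Gamma_{k,l}(s,z^>)|\le e^{-|k|_y}(C\delta^{1/10})^l .$$
Also $\sum_ke^{-|k|_y/2}\le C$, because $L\ge4$. So the terms with $l>10m$ or $|k|_y>2m\log(1/\delta)$ contribute $O(\delta^m)$. We show that all other terms vanish.

We have $dI_n\cdot Z=-\tilde\Omega(Z,X_n)$. By exactness, $\Gamma$ has mean zero in $\theta_n$. Hence $\Gamma_{0,l}=0$.

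Now let $k\ne0$, $|k|_y\le2m\log(1/\delta)$ and $l\le10m$. Then $\sum_{I_j^0=0}|k_j|\le9m$. Since $1+j|k_j|\le j^{2|k_j|}$ for $j\ge2$,
$$W(k)\le\big(C\log\tfrac1\delta\big)^{j_0}e^{2|k|_y/L}\le\delta^{-5m/L}.$$
Let $c(s)$ be the coefficient of a monomial $\prod\zeta_j^{q_j}$ in $\Gamma_{k,l}$, and put $\ell_j=q_j-q_{-j}$. Admissibility gives
$$c(s+1)=e^{2\pi i(k+\ell)\cdot\alpha^0}c(s).$$
So the Fourier transform of $c$ is supported in $2\pi((k+\ell)\cdot\alpha^0+\mathbb Z)$. It is also supported in $[-\nu,\nu]$. These two sets are disjoint, by Lemma 7 and the choice of $L$. Hence $c=0$.

Finitely supported $\zeta$ are dense, so $\Gamma_{k,l}=0$. This proves the claim.

### Step 4. The energy controls the high actions

We prove by induction that $\|I(w(j))-I^0\|_*\le\frac32\delta$ for integers $0\le j\le\delta^{2-m}$.

Assume this for all integers below $j$. Since $\|dI\cdot F\|_*\le C\varepsilon$, the curve $w$ exists on $[0,j]$ and satisfies $\|I-I^0\|_*\le2\delta$ there. In particular it stays in $\mathcal D_{1/4}$, and by (16) the claim applies to $w'$.

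Put $J=I(w(j))-I(w(0))$. By (15), (16) and the claim,
$$\sum_{n\le K}n^3|J_n|\le CK^4\delta^mj+o(\delta)=o(\delta).\tag{18}$$
By (13) and conservation of $H_0+\varepsilon P$,
$$\omega(I^0)\cdot J=O(\varepsilon+\delta^2)=o(\delta).$$
For $n>K$ we have $\omega_n(I^0)=(2\pi n)^3(1+o(1))$ uniformly. With (18), this gives $\sum_{n>K}n^3J_n=o(\delta)$.

The actions are nonnegative. So (17) and (18) imply
$$\|I(w(j))-I^0\|_*\le\|I(0)-I^0\|_*+o(\delta),$$
uniformly in $j$. This closes the induction.

Between consecutive times $jt_*$ the actions change by $O(\varepsilon)$ in the norm $\|\cdot\|_*$, because $G^t_\varepsilon-G^t_0=O(\varepsilon)$. Since $\varepsilon^{-r}=o(\delta^{2-m})$, Theorem 3 follows. ∎

## 7. Proof of Theorem 4

Write $W=W(k)$ for $k\ne0$. We use three elementary facts:
$$W\ge|k|_1,\qquad W\ge2^{\#\operatorname{supp}k},\qquad\sum_kW(k)^{-2}=\prod_n\Big(1+2\sum_{j\ge1}(1+nj)^{-2}\Big)<\infty .$$

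### Infinitely many open gaps

The random action $I_n$ has a tiny range when $n$ is large. We must therefore move $k\cdot\alpha$ using low actions only.

**Lemma 8.** For every $R$ there is $C$ with the following property. If $I\ge0$, $\|I\|_*\le R$, $k\ne0$ has $q$ nonzero entries, and $m\ge3q$, then
$$\min_{n\le3q}I_n\le W^C\Big(\max_{n\le m}|\partial_n(k\cdot\alpha)|+\sum_{n>m}I_n\Big).$$

*Proof.* By the approximation used in §3, we may assume $I\in(0,\infty)^N$ with $N$ large. Put $y=(d^2H^*)k$, $x=B^{-1}k$ and
$$\delta=\max_{n\le m}|y_n|+W\sum_{n>m}I_n .$$
By (K2) and compactness, $|y|_2\le CW$. By (7), $|x|_2^2\le C|k\cdot y|\le CW^2$.

For $j\le m$, the identity $D_jx_j=-(B^Ty)_j$ and (7) give $|x_j|\le C\delta$. For $j>m$, the identity $(Bx)_j=k_j$ gives $|x_j-k_j/B_{jj}|\le C\delta$.

Let $J=\operatorname{supp}k\cap(m,\infty)$ and $x'_j=\mathbf 1_J(j)k_j/B_{jj}$. The rows of $B$ are bounded in $\ell^1$, so
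$$|k-Bx'|_\infty\le C\delta .$$
If $J$ is empty, this gives $\delta\ge c$, and we are done.

Otherwise let $d=\#J$ and $\phi(\lambda)=\sum_{j\in J}jx_j'(\lambda-\mu_j)^{-2}$. Choose $2d-1$ indices $n\le3q$ outside $\operatorname{supp}k$. For each of them, (4) and the mean value theorem give $\xi_n\in G_n$ with $(Bx')_n=-I_n\phi(\xi_n)$. Hence $|\phi(\xi_n)|\le C\delta/I_n$.

The polynomial $Q=\phi\prod_{j\in J}(\lambda-\mu_j)^2$ has degree at most $2d-2$. Let $j_1=\min J$. By (K3),
$$|Q(\mu_{j_1})|\ge c^d,\qquad|Q(\xi_n)|\le C^dW^4\delta/I_n,\qquad|\xi_n-\xi_{n'}|\ge c\quad(n\ne n').$$
Lagrange interpolation at the points $\xi_n$ gives
$$c^d\le C^dj_1^{4d}\,W^4\,\delta\big/\min_{n\le3q}I_n .$$
Since $j_1^d\le W$ and $2^d\le W$, the lemma follows. ∎

*Proof of (a).* The events $\mathcal Q_R=\{R^{-1}n^{-2}\le X_n\le Rn^2\text{ for all }n\}$ have probability $1-O(1/R)$. It therefore suffices to work on one of them. There $\min_{n\le3q}I_n\ge W^{-C_1}$.

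Let $m$ be the last index with $w_m\ge W^{-L}$, where $L$ is a large constant. Then $3q\le m\le CW^L$, and
$$\sum_{n>m}I_n\le RW^{-L/2}\sum n^2w_n^{1/2}.$$
For $L$ large, Lemma 8 shows that at each point of $\mathcal Q_R$ some $n\le m$ has $|\partial_n(k\cdot\alpha)|\ge\kappa:=W^{-C_2}$.

Fix $n\le m$, and freeze the other coordinates. The variable $I_n$ ranges over an interval of bounded length. The first two derivatives of $k\cdot\alpha$ in $I_n$ are $O(W)$. Cut the interval into $O(W/\kappa)$ pieces, on each of which the derivative varies by at most $\kappa/2$ and the function by at most 1.

On a piece where the derivative reaches $\kappa$ in absolute value, the set $\{\|k\cdot\alpha\|_{\mathbb T}\le t\}$ has length $O(t/\kappa)$. The density of $I_n$ is $O(W^L)$. Summing over the pieces and over $n\le m$ gives
$$\mathbb P\big(\mathcal Q_R\cap\{\|k\cdot\alpha\|_{\mathbb T}\le t\}\big)\le W^{C_3}t .$$
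Take $t=\gamma W^{-C_3-2}$, sum over $k$, and let $\gamma\to0$. ∎

### Finitely many open gaps

For $I\in(0,\infty)^N$ and real $y>N$, put $\Lambda(y,I)=E(\lambda)$, where $\lambda>\lambda_N^+$ solves $p(\lambda)=\pi y$.

For integers $n>N$ we have $\omega_n=\Lambda(n,I)$. To see this, write $(A^T\omega)_n=8\mu_n$ with $n$ open gaps, and close the gaps $N+1,\dots,n$. Then $A_{nn}\to2p'(\mu_n)$, and comparison with (6) at $\zeta=\mu_n$ gives the identity.

Moreover, $E-8p^3$ is a convergent power series in $\lambda^{-1/2}$. Hence
$$g(x,I)=(2\pi)^{-3}\Lambda(1/x,I)-x^{-3}$$
is real analytic on $[0,1/N)\times(0,\infty)^N$, and $\alpha_n=g(1/n,I)$ for $n>N$.

**Lemma 9.** For distinct reals $y_1,\dots,y_q>N$, the functions $1,\omega_1,\dots,\omega_N,\Lambda(y_1,\cdot),\dots,\Lambda(y_q,\cdot)$ are linearly independent on every nonempty open subset of $(0,\infty)^N$.

*Proof.* A linear relation extends to all of $(0,\infty)^N$ by analyticity. By (6) it persists as $I_2,\dots,I_N\to0$. So we may assume $N=1$.

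Let $\Sigma=\lambda_0+\lambda_1^-+\lambda_1^+$. By (3), $\Sigma=2\mu_1$. The derivative of $E-8\sqrt S$ is a linear polynomial divided by $\sqrt S$, and it has zero period around $G_1$. It is therefore a multiple of $p'$. Comparing at infinity,
$$E=8\sqrt S+4\Sigma p,\qquad\omega_1=4\pi\Sigma .$$

The one-gap potentials are the Lamé potentials $2\mathsf m\kappa^2\operatorname{sn}^2(\kappa x\,|\,\mathsf m)$ minus their means. Here $\kappa=2\mathbf K(\mathsf m)$, with $\mathbf K$ the complete elliptic integral. Their classical band edges satisfy
$$\lambda_1^+-\lambda_0=\kappa^2,\qquad\lambda_1^--\lambda_0=(1-\mathsf m)\kappa^2 .$$
Let $\mathsf m\to1$. Then $\kappa\to\infty$, and $1-\mathsf m$ is exponentially small in $\kappa$. Write $\equiv$ for equality up to $O(\kappa^{-\infty})$.

With $\lambda=\lambda_1^++t^2$, integration of (3) gives, uniformly in $t\ge0$,
$$p-\pi\equiv t-\frac{\mu_1-\lambda_0}\kappa\arctan\frac t\kappa .$$
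Since $p-t\to0$ as $t\to\infty$, we get $\mu_1-\lambda_0\equiv2\kappa$. Together with $2\mu_1=\Sigma\equiv3\lambda_0+\kappa^2$, this gives $\Sigma\equiv12\kappa-2\kappa^2$. So, with $h=\pi(y-1)$,
$$\Lambda(y)\equiv8(t^3+\kappa^2t)+4\pi y(12\kappa-2\kappa^2),\qquad\text{where }\ t-2\arctan(t/\kappa)=h .$$
For $y_0=1$ this formula gives $\omega_1$, which we denote by $\Lambda(y_0)$.

The implicit function theorem, applied to $t/\kappa$, gives
$$t^3+\kappa^2t=h^3+\kappa^2h+\sum_{i\ge1}\kappa^{3-i}F_i(h/\kappa).$$
The $F_i$ are odd and analytic, and $F_1(s)=2(1+3s^2)\arctan s$. All odd Taylor coefficients of $F_1$ are nonzero. So for odd $l$, the coefficient of $\kappa^{2-l}$ is an odd polynomial in $h$ of degree exactly $l$.

Suppose that $\sum_{i\ge0}a_i\Lambda(y_i)$ is constant. Put $M_l=\sum a_ih_i^l$ and $M'=\pi\sum a_iy_i$. The coefficients of $\kappa^2$ and $\kappa$ give $M_1-M'=0$ and $M_1+3M'=0$. Hence $M_1=M'=0$.

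The coefficients of $\kappa^{-1},\kappa^{-3},\dots$ then give $M_3=M_5=\dots=0$. By Vandermonde, $a_i=0$ for $i\ge1$. Finally $M'=0$ gives $a_0=0$. ∎

*Proof of (b).* Fix $q\ge0$ and a closed cube $\mathcal C\subset(0,\infty)^N$. On the compact set $\mathcal C\times[0,\frac1{N+1}]^q\times\{|a|=1\}$, consider the analytic function
$$\Phi(I,x,a)=\sum_{n\le N}a_n\alpha_n(I)+\sum_{i\le q}a_{N+i}\,g(x_i,I).$$
By Lemma 9, the common zeros of the derivatives $\partial_I^\beta\Phi$, $|\beta|\ge1$, lie in the zero set of
$$\mathcal V(x)=\prod_ix_i\prod_{i<j}(x_i-x_j).$$
A decreasing sequence of analytic sets is stationary on compact sets. So the derivatives with $1\le|\beta|\le l$ already have the same common zeros, for some $l$. The Łojasiewicz inequality [BM, §6] gives
$$\max_{1\le|\beta|\le l}|\partial_I^\beta\Phi|\ge c|\mathcal V(x)|^L$$
for some $c,L>0$.

Let $k\ne0$ have exactly $q$ nonzero entries beyond $N$, at the indices $n_i$. For $x_i=1/n_i$ we have $|\mathcal V(x)|\ge W^{-q}$. So at each point of $\mathcal C$, some directional derivative of $k\cdot\alpha$ of order between 1 and $l$ has size at least $cW^{-qL}$.

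Since $\|k\cdot\alpha\|_{C^{l+1}}\le CW$, we can cut $\mathcal C$ into at most $W^C$ cubes, on each of which one such derivative keeps half that size. In one variable, $|\phi^{(j)}|\ge\kappa$ on an interval implies $|\{|\phi|\le t\}|\le C(t/\kappa)^{1/j}$. Only $O(W)$ integers lie near the range of $k\cdot\alpha$. By Fubini, for $t\le1$,
$$\big|\{I\in\mathcal C:\|k\cdot\alpha\|_{\mathbb T}\le t\}\big|\le W^{C'}t^{1/l}.$$
Take $t=\gamma W^{-l(C'+2)}$, sum over $k$, and let $\gamma\to0$. A countable union over $q$ and $\mathcal C$ finishes the proof. ∎
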